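\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}
\title[Planar neo-Hookean equilibria]{On the regularity of Lipschitz equilibria in planar neo-Hookean elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a full regularity theorem for the model system of planar nonlinear elasticity: if $h$ is smooth and convex, then every Lipschitz critical point of $\int \frac12|Du|^2+h(\det Du)$ is smooth. We assume no minimality, stationarity, smallness, or sign of the Jacobian. The same conclusion holds for area preserving equilibria with bounded pressure. An equilibrium and its conjugate map parametrize a Lagrangian surface, and the proof rests on the fact that Lewy-Yuan rotations of this surface produce quasiregular maps. When $h$ has subcubic growth, we also obtain interior estimates that depend only on the energy.
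\end{abstract}
\maketitle

\section{Introduction}

This paper concerns equilibria of planar neo-Hookean bodies, that is, critical points of
\begin{equation}\label{energy}
\int_\Omega \Big(\frac12|Du|^2+h(\det Du)\Big)dx,\qquad u:\Omega\subset\R^2\to\R^2,
\end{equation}
with $h$ convex. This is the standard example of a functional that is polyconvex but in general not convex. The smoothness of its equilibria is a basic case of the regularity problem in nonlinear elasticity (see \cite{Ball}). We show that all Lipschitz equilibria are smooth.

For smooth uniformly convex integrands in the plane, the corresponding statement is a classical theorem of Morrey \cite{Morrey}. For polyconvex integrands it is false in general. Sz\'ekelyhidi \cite{Sz}, following M\"uller and \v Sver\'ak \cite{MS}, constructed a smooth strongly polyconvex integrand on $\R^{2\times2}$ with Lipschitz critical points that are nowhere $C^1$. Guerra and Tione \cite{GT} recently showed that even minimizers of such integrands can be singular. Our result is the counterpart in elasticity of the theorem of Hirsch, Mooney and Tione \cite{HMT} that Lipschitz weak solutions of the minimal surface system in two variables are smooth.

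To state the results, let $\Omega\subset\R^2$ be open, $u:\Omega\to\R^2$ Lipschitz and $p\in L^\infty(\Omega)$. The equilibrium equation is
\begin{equation}\label{EL}
\int_\Omega\langle Du+p\cof Du,\,D\eta\rangle\,dx=0\qquad\text{for all }\eta\in C_c^\infty(\Omega;\R^2).
\end{equation}
We call $p$ the pressure, although the physical pressure has the opposite sign. The equation is completed by one of two constitutive laws, imposed almost everywhere:
\begin{enumerate}
\item[(C)] $p=h'(\det Du)$, where $h:\R\to\R$ is smooth and convex;
\item[(I)] $\det Du=1$.
\end{enumerate}
In the compressible case (C), \eqref{EL} is the Euler-Lagrange system of \eqref{energy}. In the incompressible case (I), it is the Euler-Lagrange system of the Dirichlet energy among area preserving maps, with multiplier $p$.

We first treat maps whose Jacobian stays away from zero.

\begin{thm}\label{T1}
Let $u$ be Lipschitz, let $p$ be bounded, and let \eqref{EL} hold. Suppose either that \textup{(I)} holds, or that \textup{(C)} holds and $\det Du\ge c>0$ almost everywhere. Then $u$ and $p$ are smooth. In case \textup{(I)} they are real analytic.
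\end{thm}

Two comments are in order. In case (I) the bound on the pressure cannot be dropped: the double covering map $u=re^{2i\vartheta}/\sqrt2$ is Lipschitz, preserves area, and solves \eqref{EL} with $p=\frac32\log r$. In case (C) only the values of $h$ on $[c,\infty)$ matter, so the theorem covers the physical energies that blow up as $\det Du\to0^+$; see Corollary \ref{phys}.

Our main result removes the condition on the Jacobian.

\begin{thm}\label{T2}
Let $h:\R\to\R$ be smooth and convex. Then every Lipschitz weak solution of
\begin{equation}\label{ELC}
\dv\big(Du+h'(\det Du)\cof Du\big)=0
\end{equation}
on an open subset of $\R^2$ is smooth. It is real analytic if $h$ is.
\end{thm}

Convexity of $h$ is equivalent to rank-one convexity of the integrand in \eqref{energy}, so the theorem covers all smooth elliptic integrands of this form. In particular, Lipschitz minimizers have no singular points, and Lipschitz critical points are also critical for inner variations.

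The method has a parallel in the work of Chen and Warren \cite{CW} on Hamiltonian stationary Lagrangian graphs. They isolate a scalar quantity, the phase, that solves a second order equation. They then use the Lewy-Yuan rotation \cite{Lewy,Yuan}, at low regularity, to move the graph to a position where the remaining equation has a favorable structure. Here $u$ and its conjugate map $v$ parametrize a Lagrangian surface in $\R^4$, the pressure takes the place of the phase, and a lower bound on the pressure is a semi-convexity condition on the surface. We rotate the surface in a way adapted to the \emph{lowest} value of the pressure. The rotated coordinate then differs from a linear map by a quasiregular map. This gives both an $\varepsilon$-regularity theorem and a unique continuation property at that value, and a minimum principle excludes singular points. Where the Jacobian may change sign, we use the branch points of a limiting family of quasiregular maps.

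Once solutions are known to be smooth, they obey estimates.

\begin{thm}\label{T3}
Let $h:\R\to\R$ be smooth and convex.
\begin{enumerate}
\item[(a)] Every Lipschitz weak solution of \eqref{ELC} on $\R^2$ is affine.
\item[(b)] Suppose that $|h'(t)|\le C_0(1+|t|)^{r-1}$ for some $1\le r<3$. If $u$ is a locally Lipschitz weak solution on $B_1$ and $\int_{B_1}(|Du|^2+|\det Du|^r)\le E$, then for every $k\geq0$
\[
\|Du\|_{C^k(B_{1/4})}\le C(k,h,r,E).
\]
\end{enumerate}
\end{thm}

For the model energy $\int|Du|^2+(\det Du)^2$, all interior derivatives of a Lipschitz solution are thus controlled by the energy alone. We do not prove that every minimizer of finite energy is locally Lipschitz; that question remains open.

As far as we know, earlier regularity results for \eqref{energy} require minimality, extra regularity or convexity. Minimizers are smooth outside a closed null set, by Evans \cite{Evans} for quadratic growth and by Fusco and Hutchinson \cite{FH} for the model energy. For Lipschitz minimizers, Kristensen and Mingione \cite{KM} showed that the singular set has dimension less than two. Bauman, Owen and Phillips \cite{BOP1,BOP2} studied the case where $h$ blows up at zero. They found the two maximum principles for classical solutions that reappear in Lemma \ref{minprin} and Section \ref{S51}, and proved that $C^{1,\alpha}$ equilibria are smooth. When $|h'|<1$ the integrand is convex and difference quotients apply \cite{Dengler}. In case (I), smoothness was known for $W^{2,q}$ equilibria with $q>2$ \cite{BOP3}, and partial regularity for nondegenerate Lipschitz minimizers \cite{EG}. The use of quasiregular differences in planar differential inclusions goes back to \v Sver\'ak \cite{Sv}; see also \cite{FS}. The separate treatment of degenerate Jacobians follows the example of \cite{HMT}.

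In Section 2 we rewrite \eqref{EL} as a first order system and give a criterion for $\varepsilon$-regularity. Section 3 introduces the rotations and verifies the criterion. Theorem \ref{T1} is proved in Section 4, and Theorems \ref{T2} and \ref{T3} in Section 5.

\section{The Euler-Lagrange equations as a first order system}

We use the Hilbert-Schmidt inner product on matrices. Let $J$ be the rotation through $\pi/2$, so that $\cof X=JXJ^T$, and put $\adj X=(\cof X)^T$. The map $\cof$ is a linear isometric involution, and
\begin{gather*}
X\adj X=(\adj X)X=(\det X)I,\qquad \cof(XY)=\cof X\cof Y,\\
\det(X+Y)=\det X+\langle\cof X,Y\rangle+\det Y .
\end{gather*}
Since $\dv\cof Du=0$, adding an affine function to $h$ does not change \eqref{ELC}. We therefore assume that $h(0)=h'(0)=0$.

Regularity is a local question, so we take $\Omega$ to be a disc. A matrix field is divergence free exactly when its cofactor is a gradient. Thus \eqref{EL} says that there is a Lipschitz map $v:\Omega\to\R^2$ with
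\begin{equation}\label{conj}
Dv=\cof Du+p\,Du .
\end{equation}
Let $\K\subset\R^{4\times2}$ be the set of pairs $(X,\cof X+pX)$, where $p=h'(\det X)$ in case (C), and $\det X=1$, $p\in\R$ in case (I). It is a closed smooth submanifold of dimension four, and we call its elements \emph{states}. From now on a \emph{solution} is a Lipschitz map $U=(u,v)$ with $DU\in\K$ almost everywhere. A point is \emph{regular} if $U$ is smooth near it, and \emph{singular} otherwise.

The quantities
\[
d=\det X,\qquad p,\qquad s=d+p
\]
are smooth functions on $\K$. In both cases, $d$ and $p$ are smooth nondecreasing functions of $s$. Along a solution we regard them as functions of $x$.

\begin{lem}\label{schauder}
A $C^{1,\alpha}$ solution is smooth. It is analytic in case \textup{(I)}, and in case \textup{(C)} if $h$ is analytic.
\end{lem}

\begin{proof}
Suppose that $(b\otimes\xi,b'\otimes\xi)$, with $|\xi|=1$, is tangent to $\K$. Let $\dot d,\dot p$ be the derivatives of $d,p$ along this vector. Then
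\[
b'\otimes\xi=Jb\otimes J\xi+p\,b\otimes\xi+\dot pX,\qquad \dot d=Jb\cdot XJ\xi .
\]
Applying the first equation to $J\xi$ gives $Jb=-\dot p\,XJ\xi$. Hence $|b|^2=-\dot p\,\dot d\le0$, and $b=0$. It follows that $\dot p=0$, because $\dot p=h''\dot d$ in case (C) and $X$ is invertible in case (I). So $b'=0$.

Thus no tangent space of $\K$ contains a matrix of rank one. This means that $DU\in\K$ is locally an elliptic system of four first order equations for four unknowns. A $C^{1,\alpha}$ solution of such a system is smooth, and is analytic if the system is \cite[Chapter 6]{Morrey}.
\end{proof}

Let $M_0\in\K$ and let $\K_0\subset\K$ be compact. We call $(M_0,\K_0)$ \emph{coercive} if $\K_0$ contains an open neighborhood $\mathcal V$ of $M_0$ in $\K$ with the following property. For each $M\in\mathcal V$ there is a linear combination $\N_M$ of the $2\times2$ minors on $\R^{4\times2}$, with coefficients bounded independently of $M$, such that
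\begin{equation}\label{coercive}
|M'-M|^2\le \N_M(M'-M)\qquad\text{for all }M'\in\K_0 .
\end{equation}
This is a one-sided substitute for the monotonicity condition in \cite[Lemma 3.1]{CW}: only one of the two states has to be near $M_0$. The next proof is the usual blow-up argument (cf.\ \cite{Evans}).

\begin{lem}\label{epsreg}
Let $(M_0,\K_0)$ be coercive. There are $\varepsilon,\alpha,C>0$ such that if $U$ is a solution on $B_1$ with $DU\in\K_0$ almost everywhere and
\[
\fint_{B_1}|DU-M_0|^2\le\varepsilon^2,
\]
then $U$ is smooth in $B_{1/2}$ and $\|DU\|_{C^\alpha(B_{1/2})}\le C$.
\end{lem}

\begin{proof}
For $V\in W^{1,2}$ and a cutoff function $\eta$ we have $\int\N_M(D(\eta V))=0$. Hence, if $|DV|^2\le\N_M(DV)$ almost everywhere, then
\begin{equation}\label{cacc}
\fint_{B_\rho}|DV|^2\le \frac{C}{\rho^2}\fint_{B_{2\rho}}|V|^2 .
\end{equation}
By \eqref{coercive}, this applies to $V=U-Mx-c$ for all $M\in\mathcal V$ and $c\in\R^4$.

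Fix a compact neighborhood $\mathcal V'\subset\mathcal V$ of $M_0$. We claim that there are $\theta\in(0,\frac14)$ and $\varepsilon_0>0$ such that, whenever $M\in\mathcal V'$ and $\fint_{B_1}|DU-M|^2\le\varepsilon_0^2$, there is $M'\in\K$ with
\begin{equation}\label{decay}
\fint_{B_\theta}|DU-M'|^2\le\frac14\fint_{B_1}|DU-M|^2 .
\end{equation}
Suppose that this fails for a given $\theta$. Then there are counterexamples $U_j,M_j$ with $M_j\to M\in\mathcal V'$ and $0<\varepsilon_j^2=\fint_{B_1}|DU_j-M_j|^2\to0$. Let $V_j=(U_j-M_jx-c_j)/\varepsilon_j$, with $c_j$ chosen so that $V_j$ has mean zero. A subsequence converges to some $V$, weakly in $W^{1,2}$ and strongly in $L^2$. Since $\K$ is smooth and $\K_0$ is compact,
\[
\operatorname{dist}(DV_j,T_{M_j}\K)\le C\varepsilon_j|DV_j|^2\to0\quad\text{in }L^1 .
\]
So $DV\in T_M\K$ almost everywhere. Letting $M'\to M$ in \eqref{coercive} shows that $|N|^2\le\N_M(N)$ for $N\in T_M\K$. Therefore \eqref{cacc} applies to all derivatives of all mollifications of $V$. It follows that $V$ is smooth and $|D^2V|\le C$ on $B_{1/2}$.

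Choose states $M_j'=M_j+\varepsilon_jDV(0)+o(\varepsilon_j)$. They lie in $\mathcal V$ for large $j$, and \eqref{cacc} gives
\[
\limsup_{j\to\infty}\varepsilon_j^{-2}\fint_{B_\theta}|DU_j-M_j'|^2\le\frac C{\theta^2}\fint_{B_{2\theta}}|V-V(0)-DV(0)x|^2\le C\theta^2 .
\]
Here $C$ does not depend on $\theta$. For small $\theta$ this is a contradiction, which proves the claim.

Inequality \eqref{decay} implies $|M'-M|^2\le C\fint_{B_1}|DU-M|^2$. If $\varepsilon$ is small, we can therefore iterate it at each point of $B_{1/2}$, starting from radius $\frac12$ and from $M_0$, without leaving $\mathcal V'$. Campanato's criterion gives the H\"older bound, and Lemma \ref{schauder} gives smoothness.
\end{proof}

We also need some standard facts from \cite[Chapters 3 and 5]{AIM}. A map $F\in W^{1,2}_{loc}$ from a planar domain to $\R^2$ is \emph{$K$-quasiregular} if $|DF|^2\le K\det DF$ almost everywhere. We allow constant maps. A \emph{branch point} is a point near which $F$ is not injective.
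\begin{enumerate}
\item[(Q1)] $\int\eta^2|DF|^2\le C(K)\int|F|^2|D\eta|^2$ for cutoff functions $\eta$. Locally uniform limits of $K$-quasiregular maps are $K$-quasiregular.
\item[(Q2)] On a disc, $F=g\circ\chi$ with $g$ holomorphic and $\chi$ a quasiconformal homeomorphism of the plane fixing $0$ and $1$. Both $\chi$ and $\chi^{-1}$ are locally H\"older continuous. So a nonconstant $F$ has discrete fibers and isolated branch points, and does not vanish to infinite order anywhere.
\item[(Q3)] Let $K$-quasiregular maps $F_j$ converge locally uniformly to a nonconstant $F$. If $x$ is not a branch point of $F$, then $F_j$ is injective on a fixed neighborhood of $x$ for large $j$. If $x$ is a branch point of $F$, then each neighborhood of $x$ contains a branch point of $F_j$ for large $j$.
\end{enumerate}
Property (Q3) is Hurwitz's theorem for the holomorphic factors in (Q2), since the normalized homeomorphisms $\chi_j$ form a compact family.

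\section{Lewy-Yuan rotations}

We begin with the geometric picture, which explains the formulas below but is not needed in their proofs. Put $G=Du^TDu$. By \eqref{conj},
\begin{equation}\label{lagr}
Du^TDv=dI+pG .
\end{equation}
This matrix is symmetric, so $U=(u,v)$ parametrizes a Lagrangian surface. If $u$ is a diffeomorphism with $d>0$, the surface is the gradient graph $v=D\Psi(u)$ of the Airy stress function $\Psi$, and
\[
D^2\Psi=d\,(Du\,Du^T)^{-1}+pI .
\]
A bound $p\ge q$ therefore makes $\Psi-q|y|^2/2$ convex. For the gradient graph of a convex function $\psi(y)$, the Lewy-Yuan rotation through $\pi/4$ takes $(y+D\psi(y))/\sqrt2$ as the new base coordinate. Chen and Warren show that this is a good coordinate even if $\psi$ is only $C^1$ \cite[Proposition 4.1]{CW}.

We adapt the rotation to a given \emph{base state}
\[
M=(A,\cof A+qA),\qquad a=\det A .
\]
If $a>0$, the change $(u,v)\mapsto((\adj A)u,\,A^T(v-qu))$ preserves the Lagrangian condition and makes the Hessian of the potential equal to $I$ at $M$. Omitting the factor $\sqrt2$, the rotated coordinate is then
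\begin{equation}\label{xbar}
\bar x=(\adj A)u+A^T(v-qu).
\end{equation}
This expression makes sense for every solution and every base state.

Let $M'=(X,\cof X+pX)$ be a second state, with $d=\det X$. Write
\[
M'-M=(Z,Y),\qquad \tau=p-q,\qquad H=(\adj A)Z,\qquad \hat H=H+\cof H .
\]
Then $Y-qZ=\cof Z+\tau X$, and $\tau(d-a)\ge0$. The linear map \eqref{xbar} sends $M$ to $2aI$, and sends $M'-M$ to
\begin{equation}\label{R}
R=(\adj A)Z+A^T(Y-qZ)=\hat H+\tau A^TX .
\end{equation}

\begin{lem}\label{identity}
With this notation,
\begin{equation}\label{key}
\det R=\frac12|\hat H|^2+\tau a|Z|^2+\tau(d-a)|A|^2+\tau^2ad .
\end{equation}
Moreover, $\frac12|\hat H|^2=|H|^2+2\det H$ and $\det H=a\det Z$.
\end{lem}

\begin{proof}
The last two identities are immediate. Since $\cof\hat H=\hat H$,
\[
\det R=\frac12|\hat H|^2+\tau\langle\hat H,A^TX\rangle+\tau^2ad .
\]
We have $\langle H,A^TX\rangle=\langle AH,X\rangle=a\langle Z,X\rangle$. Next we use $\cof H=A^T\cof Z$, together with $(\cof Z)Z^T=(\det Z)I$ and $AA^TA=|A|^2A-a\cof A$. This gives
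\begin{align*}
\langle\cof H,A^TX\rangle&=\langle AA^T\cof Z,Z\rangle+\langle\cof Z,AA^TA\rangle\\
&=|A|^2\big(\det Z+\langle\cof Z,A\rangle\big)-a\langle Z,A\rangle\\
&=|A|^2(d-a)-a\langle Z,A\rangle .
\end{align*}
The sum of the two terms is $a|Z|^2+|A|^2(d-a)$.
\end{proof}

The only term in \eqref{key} that can be negative when $a,d>0$ is $\tau a|Z|^2$. It has the good sign if the base state has the lowest pressure.

\begin{prop}\label{qr}
Let $M$ be a state with $a>0$, and let $U$ be a solution with $s\ge s(M)$ almost everywhere. Then
\[
\Phi=\bar x-2ax
\]
is $K$-quasiregular, and $|DU-M|^2\le C|D\Phi|$ almost everywhere. The constants depend only on the constitutive law and on upper bounds for $|DU|$, $|M|$ and $1/a$.
\end{prop}

\begin{proof}
Take $M'=DU(x)$, so that $D\Phi=R$, $\tau\ge0$ and $d\ge a$. By \eqref{key} and \eqref{R},
\[
\det R\ge\frac12|\hat H|^2+a^2\tau^2,\qquad |R|^2\le2|\hat H|^2+C\tau^2 .
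\]
Thus $\Phi$ is quasiregular, and $|\hat H|+\tau\le C|R|$.

Next, $(\adj A)X=aI+H$ has determinant $ad\ge a^2$, so $\det H\ge-a\tr H$. Hence
\[
|H|^2=\frac12|\hat H|^2-2\det H\le\frac12|\hat H|^2+a\tr\hat H\le C|R| ,
\]
where we used that $R$ is bounded. Finally, $Z=AH/a$ and $|M'-M|^2\le C(|Z|^2+\tau^2)$.
\end{proof}

\begin{prop}\label{coer}
Let $M_0\in\K$ and $L>|M_0|$. The pair $(M_0,\K_0)$ is coercive in each of the following cases:
\begin{enumerate}
\item[(i)] $d(M_0)>0$ and $\K_0=\{M'\in\K:|M'|\le L,\ s(M')\ge s(M_0)-\delta\}$, where $\delta>0$ is sufficiently small;
\item[(ii)] \textup{(C)} holds, $d(M_0)=0$ and $\K_0=\{M'\in\K:|M'|\le L\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ be near $M_0$ and let $M'\in\K_0$. The quadratic forms
\[
\N^0=\det R-2a\det Z,\qquad \N^1=\langle\cof Z,Y-qZ\rangle
\]
are linear combinations of minors of $(Z,Y)$, with bounded coefficients. It suffices to bound some combination of them below by $c(|Z|^2+\tau^2)$. By Lemma \ref{identity},
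\begin{equation}\label{N0}
\N^0\ge|H|^2+\tau a|Z|^2+\tau^2ad .
\end{equation}

In case (i), take $\delta$ small and $M$ close to $M_0$. Then $a,d\ge d(M_0)/2$ and $\tau\ge-2\delta$. Since $|H|\ge a|Z|/|A|$, the term $|H|^2$ absorbs $\tau a|Z|^2$, and $\N^0\ge c(|Z|^2+\tau^2)$.

In case (ii), let $k>0$ bound $h''$ on $[-L^2,L^2]$. Then $\tau(d-a)\ge\tau^2/k$ and $|\tau|\le C|Z|$. We have $\langle\cof Z,A\rangle=\tr H$ and $d-a=\tr H+\det Z$. Therefore
\[
\N^1=|Z|^2+\tau\langle\cof Z,X\rangle=|Z|^2+2\tau(d-a)-\tau\tr H\ge|Z|^2-\frac k4|H|^2 .
\]
With \eqref{N0} this gives $\N^1+\frac k4\N^0\ge(1-C|a|)|Z|^2$. The right side is at least $\frac12|Z|^2$ when $M$ is close to $M_0$.
\end{proof}

\subsection{When the base state is degenerate}
In this subsection we assume (C). If $A$ has rank one, then $q=0$, and \eqref{xbar} reduces, up to a similarity of the target, to one of the maps
\[
F_\xi=F_\xi[U]=(\xi\cdot u,\ J\xi\cdot v),\qquad|\xi|=1 .
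\]
Write $p=\kappa d$. Here $\kappa=h'(d)/d\ge0$ is a continuous function of $d$, with value $h''(0)$ at $d=0$. Using \eqref{conj} and $XJX^T=(\det X)J$, we find
\begin{equation}\label{beltrami}
\nabla(J\xi\cdot v)=(I+\kappa G)J\nabla(\xi\cdot u).
\end{equation}
Hence $\det DF_\xi\ge|\nabla(\xi\cdot u)|^2\ge c|DF_\xi|^2$. So \emph{all the maps $F_\xi$ are $K$-quasiregular}, with $K$ depending only on $h$ and the Lipschitz constant of $u$. No condition on the sign of $d$ is needed.

The next two lemmas are in the spirit of the theory of $\sigma$-harmonic maps \cite{AN,BMN}. We include the short proofs.

\begin{lem}\label{sign}
Suppose that no $F_\xi$ has a branch point in a connected open set $D$. Then either $d\ge0$ almost everywhere in $D$, or $d\le0$ almost everywhere in $D$.
\end{lem}

\begin{proof}
By (Q3) and compactness of the circle, each point of $D$ is the center of a disc on which all the $F_\xi$ are injective. For $x\neq x'$ in such a disc, we claim that
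\[
\big(u(x)-u(x')\big)\cdot\big(v(x)-v(x')\big)\ne0 .
\]
Otherwise some $\xi$ is orthogonal to the first vector while $J\xi$ is orthogonal to the second, and then $F_\xi(x)=F_\xi(x')$.

The set of pairs of distinct points in a disc is connected, so the product has a fixed sign on the disc. This sign is locally constant, hence constant, on $D$. Letting $x'\to x$, we see that $Du^TDv$ is semidefinite with this sign almost everywhere. By \eqref{lagr}, $Du^TDv=d(I+\kappa G)$.
\end{proof}

\begin{lem}\label{lewy}
Suppose that $U$ is a smooth solution near $0$, that $F_\xi$ is not constant, and that $\nabla(\xi\cdot u)(0)=0$. Then $0$ is a branch point of $F_\xi$.
\end{lem}

\begin{proof}
By (Q2), $F_\xi-F_\xi(0)$ has a lowest nonzero homogeneous Taylor term $(\Pi^1,\Pi^2)$. By \eqref{beltrami}, its degree $m$ is at least two, and $\nabla\Pi^2=SJ\nabla\Pi^1$, where $S=(I+\kappa G)(0)$. Substitute $x=Tz$, where $\det T=1$ and $T^TST=\sqrt{\det S}\,I$. Then $\Pi^1+i\Pi^2/\sqrt{\det S}$ is holomorphic in $z$, so it is a nonzero multiple of $z^m$. Thus $F_\xi$ has local degree $m\ge2$ at $0$.
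\end{proof}

\begin{lem}\label{degenerate}
Let $U_j$ be uniformly Lipschitz solutions on discs that exhaust $\R^2$, converging locally uniformly to $U_\infty$. Suppose that $F_\xi[U_\infty]$ is constant for some $\xi$. Then $DU_j$ converges in $L^2_{loc}$ to a constant state $M$ with $d(M)=0$.
\end{lem}

\begin{proof}
By (Q1), $\nabla(\xi\cdot u_j)\to0$ in $L^2_{loc}$. Hence $d_j\to0$ and $p_j\to0$ in $L^2_{loc}$. Since $\Delta u_j=-\dv(p_j\cof Du_j)$, the limit $u_\infty$ is harmonic. It is also Lipschitz on $\R^2$, so $Du_\infty=A$ is constant, and $A^T\xi=0$. Testing the equation with $\eta^2(u_j-u_\infty)$ shows that $Du_j\to A$ in $L^2_{loc}$. Then \eqref{conj} gives $Dv_j\to\cof A$ in $L^2_{loc}$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We need a minimum principle for smooth solutions (cf.\ \cite{BOP1,BOP3}).

\begin{lem}\label{minprin}
Let $U$ be a smooth solution with $d>0$ on a connected open set. If $s$ attains its minimum, then $U$ is affine.
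\end{lem}

\begin{proof}
The equation reads $\Delta u=-(\cof Du)\nabla p$. Hence
\[
\langle\cof Du,D\Delta u\rangle=\dv\big((\adj Du)\Delta u\big)=-\dv\big((\cof G)\nabla p\big).
\]
Computing $\Delta\det Du$, and using complex notation for $u$, we obtain
\begin{equation}\label{dp}
\Delta d+\dv\big((\cof G)\nabla p\big)=2\sum_{i=1}^2\det D\partial_iu=4\big(|u_{zz}|^2-|u_{\bar z\bar z}|^2\big).
\end{equation}
We have $\nabla d=\beta\nabla s$ and $\nabla p=(1-\beta)\nabla s$, where $\beta$ is smooth and $0\le\beta\le1$. In particular, $|\nabla d|+|u_{z\bar z}|\le C|\nabla s|$ on compact sets. Differentiating $d=|u_z|^2-|u_{\bar z}|^2$ gives
\[
d_z=u_{zz}\overline{u_z}+u_z\overline{u_{z\bar z}}-u_{z\bar z}\overline{u_{\bar z}}-u_{\bar z}\overline{u_{\bar z\bar z}} .
\]
Since $d>0$, on each compact set there is $\mu<1$ with
\begin{equation}\label{uzz}
|u_{zz}|\le\mu|u_{\bar z\bar z}|+C|\nabla s| .
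\end{equation}
So \eqref{dp} yields, locally,
\[
\dv\big((\beta I+(1-\beta)\cof G)\nabla s\big)\le C|\nabla s|^2-c|u_{\bar z\bar z}|^2 .
\]
The coefficient matrix is positive definite. By the strong maximum principle, $s$ is constant. Then $u_{z\bar z}=0$ and $u_{\bar z\bar z}=0$, and $u_{zz}=0$ by \eqref{uzz}. Thus $u$ is affine and $p$ is constant, so $v$ is affine too.
\end{proof}

The next lemma blows up a singular point along points where $s$ is nearly as small as possible. It will be used again in Section 5.

\begin{lem}\label{blowup}
Let $x_0$ be a singular point of a solution $U$, with $d\ge0$ almost everywhere near $x_0$. Put
\[
s_0=\lim_{\rho\to0}\ \essinf_{B_\rho(x_0)}s .
\]
There are a state $M_0$ with $s(M_0)=s_0$, a number $\varepsilon>0$, points $x_j\to x_0$ and radii $r_j\to0$ such that the solutions
\[
U_j(x)=\frac{U(x_j+r_jx)-U(x_j)}{r_j}
\]
have the following properties.
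\begin{enumerate}
\item[(a)] $x_0\notin B_{r_j/2}(x_j)$, and $\fint_{B_1}|DU_j-M_0|^2=\varepsilon^2$.
\item[(b)] $U_j\to U_\infty$ locally uniformly on $\R^2$, and in $C^1(B_{1/2})$.
\item[(c)] On $B_{1/2}$, $U_\infty$ is a smooth solution with $s\ge s_0$, and $DU_\infty(0)=M_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose Lebesgue points $x_j\ne x_0$ of $DU$ with $x_j\to x_0$ and $s(x_j)\to s_0$. We may assume that $DU(x_j)\to M_0\in\K$, and then $d(M_0)\ge0$. By Proposition \ref{coer} and the definition of $s_0$, there is a coercive pair $(M_0,\K_0)$ such that $DU\in\K_0$ almost everywhere near $x_0$. Let $\varepsilon$ be given by Lemma \ref{epsreg}, and set
\[
E_j(\rho)=\fint_{B_\rho(x_j)}|DU-M_0|^2 .
\]
For large $j$ we have $E_j(0^+)<\varepsilon^2$. On the other hand, $E_j(4|x_j-x_0|)>\varepsilon^2$, since otherwise Lemma \ref{epsreg} would make $x_0$ regular. So there is $r_j<4|x_j-x_0|$ with $E_j(r_j)=\varepsilon^2$.

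By Lemma \ref{epsreg}, the $U_j$ are smooth in $B_{1/2}$ with uniform $C^{1,\alpha}$ bounds. This proves (a), and (b) for a subsequence. Part (c) follows from (b) and Lemma \ref{schauder}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that $x_0$ is singular, and apply Lemma \ref{blowup}. Write $M_0=(A,\cof A+qA)$. By hypothesis, $a=\det A>0$. By (c), we have $d\ge a$ for $U_\infty$ on $B_{1/2}$, and $s$ attains its minimum at the origin. Lemma \ref{minprin} gives
\begin{equation}\label{flat}
U_\infty(x)=M_0x\qquad\text{on }B_{1/2}.
\end{equation}
We use the rotation to carry this information to $B_1$.

Let $\rho_j=|x_j-x_0|+\sqrt{r_j}$ and $s_j=\essinf_{B_{\rho_j}(x_0)}s$, so that $s_j\to s_0$. There are states $M_j\to M_0$ with $s(M_j)=s_j$: multiply $A$ by a scalar in case (C), and change $q$ in case (I). On $B_{1/\sqrt{r_j}}$, the solution $U_j$ satisfies $s\ge s(M_j)$ almost everywhere. Let $\Phi_j$ be the map of Proposition \ref{qr} for $U_j$ and $M_j$. These maps are $K$-quasiregular with $K$ independent of $j$. They converge locally uniformly on $\R^2$ to
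\[
\Phi_\infty=(\adj A)u_\infty+A^T(v_\infty-qu_\infty)-2ax .
\]
By (Q1), $\Phi_\infty$ is quasiregular on $\R^2$. It vanishes on $B_{1/2}$ by \eqref{flat}, so it vanishes identically by (Q2). By (Q1) again, $D\Phi_j\to0$ in $L^2(B_1)$. Proposition \ref{qr} now gives
\[
\int_{B_1}|DU_j-M_j|^2\le C\int_{B_1}|D\Phi_j|\to0 .
\]
This contradicts Lemma \ref{blowup}(a). Hence $U$ is smooth, and so is $p$. Analyticity follows from Lemma \ref{schauder}.
\end{proof}

\begin{cor}\label{phys}
Let $h$ be smooth and convex on $(0,\infty)$. Then every Lipschitz weak solution of \eqref{ELC} with $\det Du\ge c>0$ almost everywhere is smooth.
\end{cor}

\begin{proof}
Cut off $h''$ below $c$ and integrate twice. This gives a smooth convex function on $\R$ that agrees with $h$ on $[c,\infty)$, and Theorem \ref{T1} applies.
\end{proof}

\section{Proof of Theorem \ref{T2}}

\begin{proof}
If some $F_\xi$ is constant on the disc $\Omega$, then $d=0$ and $p=0$ almost everywhere, and $u$ is harmonic. So we assume that no $F_\xi$ is constant. Fix $x_0\in\Omega$. There are two cases.

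\emph{Case 1: there are unit vectors $\xi_j$ and branch points $y_j\ne x_0$ of $F_{\xi_j}$ with $y_j\to x_0$.} Let $r_j=|y_j-x_0|$ and $U_j(x)=(U(x_0+r_jx)-U(x_0))/r_j$. Passing to a subsequence, we may assume that
\[
\xi_j\to\xi,\qquad (y_j-x_0)/r_j\to\omega\in\partial B_1,\qquad U_j\to U_\infty\ \text{ locally uniformly on }\R^2 .
\]
The two sequences $F_{\xi_j}[U_j]$ and $F_\xi[U_j]$ have the same limit $F=F_\xi[U_\infty]$.

Suppose that $F$ is not constant. The maps in the first sequence have branch points tending to $\omega$. So $\omega$ is a branch point of $F$, by (Q3). But the branch points of the single map $F_\xi[U]$ are isolated. For large $j$, the maps in the second sequence therefore have no branch point in $B_2\setminus\{0\}$. This contradicts (Q3).

Thus $F$ is constant. By Lemma \ref{degenerate}, $DU_j\to M$ in $L^2(B_1)$ for a state $M$ with $d(M)=0$. Proposition \ref{coer}(ii) and Lemma \ref{epsreg} show that $x_0$ is regular.

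\emph{Case 2: in some punctured disc $D$ centered at $x_0$, no $F_\xi$ has a branch point.} By Lemma \ref{sign}, $d$ does not change sign in $D$. Let $\sigma$ be a reflection of $\R^2$. Replacing $(u,v,h(t))$ by $(\sigma u,-\sigma v,h(-t))$ preserves the equation and the family of maps $F_\xi$, and reverses the sign of $d$. So we may assume that $d\ge0$ in $D$.

Suppose that $x_0$ is singular, and apply Lemma \ref{blowup}. If $s_0>0$, then $d$ has a positive lower bound near $x_0$, and Theorem \ref{T1} shows that $x_0$ is regular. Hence $s_0=0$, and $\det Du_\infty(0)=0$. Choose $\xi$ with $\nabla(\xi\cdot u_\infty)(0)=0$, and let $F=F_\xi[U_\infty]$. By (Q1), $F$ is quasiregular on $\R^2$.

By Lemma \ref{blowup}(a), $B_{r_j/2}(x_j)\subset D$ for large $j$. So $F_\xi[U_j]$ has no branch point in $B_{1/2}$. If $F$ were not constant on $\R^2$, it would not be constant near $0$, by (Q2). Then $0$ would be a branch point of $F$ by Lemma \ref{lewy}, contrary to (Q3). Thus $F$ is constant.

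By Lemma \ref{degenerate}, $DU_j$ converges in $L^2(B_1)$ to a constant state. This state is $DU_\infty(0)=M_0$, which contradicts Lemma \ref{blowup}(a).

So every point is regular. Analyticity follows from Lemma \ref{schauder}.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}\label{S51}

By Theorem \ref{T2}, we may assume that $u$ is smooth. Following \cite{BOP1}, put
\[
e=\frac12|Du|^2,\qquad Q=e+d\,h'(d)-h(d)\ge e .
\]

\begin{lem}\label{Pfunction}
Where $|Du|\le L$, we have
\begin{equation}\label{P1}
\Delta Q\ge c|D^2u|^2-C|\nabla Q|^2,
\end{equation}
with $c,C>0$ depending only on $h$ and $L$. Where $e>0$, we have
\begin{equation}\label{P2}
\dv\Big(\frac{\nabla Q}{e}\Big)\ge-\frac{|\nabla Q|^2}{2e^2}.
\end{equation}
\end{lem}

\begin{proof}
The equation gives $Du^T\Delta u=-d\,h''(d)\nabla d$. Hence
\[
\nabla Q=\nabla e-Du^T\Delta u,\qquad\Delta Q=|D^2u|^2-|\Delta u|^2 .
\]
Fix a point, and rotate the domain and the target so that $Du=\operatorname{diag}(\lambda_1,\lambda_2)$ there, with $\lambda_i\in\R$. Put $\alpha=u^1_{11}$, $\beta=u^1_{22}$, $\gamma=u^2_{12}$. Then $\Delta Q=N_1+N_2$, where $N_1=2(\gamma^2-\alpha\beta)$ and $N_2$ is obtained by exchanging the indices $1$ and $2$. It suffices to treat $N_1$.

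With $k=h''(d)$, the first component of the equation is
\[
(1+k\lambda_2^2)\alpha+\beta+k\lambda_1\lambda_2\gamma=0 .
\]
Set $\nu=k\lambda_2/(1+k\lambda_2^2)$ and $\mu=\lambda_2\nu\in[0,1)$. Then
\[
\alpha=-(1-\mu)\beta-\nu\lambda_1\gamma,\qquad Q_1=\lambda_2\gamma-\lambda_1\beta,\qquad e_1=\lambda_1\alpha+\lambda_2\gamma ,
\]
where $Q_1=\partial_1Q$ and $e_1=\partial_1e$. Substituting, we find
\[
N_1=2(1+\mu)\gamma^2+2(1-\mu)\beta^2-2\nu\gamma Q_1 .
\]
If $|Du|\le L$, then $\nu$ is bounded and $1-\mu\ge c$. So $N_1\ge c(\alpha^2+\beta^2+\gamma^2)-CQ_1^2$, which gives \eqref{P1}.

Using $2e=\lambda_1^2+\lambda_2^2$, we also find
\[
N_1-\frac{Q_1e_1}e=(1+\mu)\Big(2\gamma^2-\frac{\lambda_2\gamma Q_1}e\Big)+(1-\mu)\Big(2\beta^2+\frac{\lambda_1\beta Q_1}e\Big).
\]
The right side is at least $-(2\lambda_2^2+\lambda_1^2)Q_1^2/(8e^2)\ge-Q_1^2/(2e)$. This gives \eqref{P2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
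(a) By \eqref{P1}, $\exp(CQ)$ is a bounded subharmonic function on $\R^2$. It is therefore constant, and then \eqref{P1} gives $D^2u=0$.

(b) We first bound $t_1=\max_{\overline B_{1/2}}Q$, by a level set argument of the type introduced by Domar \cite{Domar}. Let $\theta=1/r\in(\frac13,1]$. We have $Q\le e+C(1+|d|^r)$ and $|d|\le e$. Hence $\int_{B_1}Q\le C(1+E)$, and there is $T\ge1$ such that
\[
cQ^\theta\le e\le Q\qquad\text{on }\{Q\ge T\}.
\]
We may assume that $t_1\ge2T$. Define
\[
\delta_j=\delta t_j^\theta,\qquad t_{j+1}=t_j+\delta_j,\qquad S_j=\{x\in B_1:|Q-t_j|\le \delta_j\} .
\]
Fix $\delta\in(0,\frac12]$ so small that $e\ge2\delta_j$ on $S_j$. On $S_j$ we have $t_j/2\le Q\le2t_j$. Each point lies in a bounded number of the sets $S_j$, so $\sum_jt_j|S_j|\le C(1+E)$.

Let $\rho_1=\frac12$, and for $j\geq 2$ let $\rho_{j}$ be the supremum of the radii $\rho<1$ such that $Q\le t_{j}$ on $B_\rho$. Then $\rho_j\uparrow1$. Suppose that $\ell=(\rho_{j+1}-\rho_j)/2$ is positive. On $B_{\rho_{j+1}}$, the function $w=(Q-t_j+\delta_j)_+$ vanishes outside $S_j$, and $w\le2\delta_j\le e$ on $S_j$. Let $\eta$ be a cutoff function for $B_{\rho_j+\ell}$ in $B_{\rho_{j+1}}$, with $|\nabla\eta|\le2/\ell$. Testing \eqref{P2} with $\eta^2w$ gives
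\[
\int\eta^2\frac{|\nabla w|^2}e\le C\int\frac{w^2|\nabla\eta|^2}e\le C\delta_j^2\ell^{-2}t_j^{-\theta}|S_j| .
\]
Since $e\le2t_j$ on $S_j$, the Cauchy-Schwarz inequality yields
\[
\int_{B_{\rho_j+\ell}}\big(|\nabla w|+w\big)\le C\delta_j\ell^{-1}t_j^{(1-\theta)/2}|S_j| .
\]
By \eqref{P1}, $Q$ satisfies the maximum principle. So for every $\rho\in(\rho_j,\rho_j+\ell)$,
\[
\delta_j\le\max_{\partial B_\rho}w\le\int_{\partial B_\rho}\big(|\nabla w|+w\big).
\]
Integrating in $\rho$, we obtain $\ell^2\le Ct_j^{(1-\theta)/2}|S_j|$. Summing over $j$,
\[
\frac12=\sum_j(\rho_{j+1}-\rho_j)\le C\Big(\sum_jt_j|S_j|\Big)^{1/2}\Big(\sum_jt_j^{-(1+\theta)/2}\Big)^{1/2}.
\]
Because $\theta>\frac13$, the last sum is at most
\[
C\int_{t_1}^\infty t^{-(1+3\theta)/2}\,dt=Ct_1^{(1-3\theta)/2}.
\]
Therefore $t_1\le C(1+E)^{2/(3\theta-1)}$. This bounds $|Du|$ on $B_{1/2}$.

Suppose now that $(\frac12-|x|)|D^2u|$ is not bounded on $B_{1/2}$ in terms of $h$, $r$ and $E$. Take a sequence of solutions for which its maximum tends to infinity, and rescale about the maximum points. We obtain solutions on discs exhausting $\R^2$, with a uniform Lipschitz bound, $|D^2u|\le2$ and $|D^2u(0)|=1$. The system \eqref{ELC} satisfies the Legendre-Hadamard condition, so by Schauder estimates a subsequence converges in $C^2_{loc}$. The limit is an entire Lipschitz solution that is not affine, contrary to (a). Thus $D^2u$ is bounded on $B_{1/3}$, and Schauder estimates bound all higher derivatives on $B_{1/4}$.
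\end{proof}

\end{document}
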